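\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\ba}{\mathbf a}
\newcommand{\lr}{\lambda_{\rm rad}}

\begin{document}

\title[First excited states of the scalar field equation]{Energy quantization and first excited states\\ for the scalar field equation in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, for large $p$, the solutions of
\[
-\Delta u+u=|u|^{p-1}u\quad\mbox{in }\R^2
\]
whose energy is at most $5-\delta$ times that of the ground state. Up to sign and isometries there are exactly four nontrivial ones. In particular the sign-changing solution of least energy is unique and has the symmetries of a square, and the ratio of its energy to the ground state energy tends to $\frac{25}{4}(\frac23)^{18/25}=4.6676\ldots$ The second excited state has the symmetries of a regular pentagon, and the third is radial.
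\end{abstract}

\maketitle

\section{Introduction}

We consider the real-valued solutions of the scalar field equation
\begin{equation}\label{P}
-\Delta u+u=|u|^{p-1}u\quad\mbox{in }\R^2,\qquad u\in H^1(\R^2), \tag{$\mathcal P_p$}
\end{equation}
for large $p$, and order them by the energy
\[
\E_p(u):=p\int_{\R^2}\big(|\nabla u|^2+u^2\big)\,dx=p\int_{\R^2}|u|^{p+1}dx ,
\]
which on solutions is a fixed multiple of the action.

\medskip

The lowest level is well understood. By \cite{GNN,Kwong} the positive solution $Q_p$ is radial and unique up to translations. It is the ground state, and we write $E_p:=\E_p(Q_p)$. All other nontrivial solutions, apart from the translates of $\pm Q_p$, change sign, and many are known. For each number of nodes there is a radial one, unique up to sign (see \cite{BWil} for existence, and \cite{CGY}, \cite[Section 6]{ZZ} for uniqueness in the plane). Nonradial solutions made of many distant bumps were constructed in \cite{MPW}, with dihedral symmetry of order $k\ge7$, and in \cite{AMPW}, without any symmetry.

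\medskip

Much less is known about the \emph{first excited state}, that is, the sign-changing solution of least energy. Minimization on the nodal Nehari set does not produce it, because that infimum equals $2E_p$ and is not attained. Weth \cite{Weth} proved that sign-changing solutions satisfy
\[
\E_p(u)\ge(2+\epsilon_p)E_p
\]
for some unspecified $\epsilon_p>0$. Upper bounds come from symmetric constructions; see \cite{CS} and, for related equations, \cite{CPW,CMP}. To our knowledge neither the second critical level nor the shape of the corresponding solution has been determined for any exponent, in any dimension larger than one.

\medskip

We answer these questions in the plane for large $p$. This regime has been studied in depth for the Lane--Emden problem $-\Delta u=|u|^{p-1}u$ in bounded domains. Positive solutions of bounded energy split into spikes modelled on
\begin{equation}\label{U}
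U(y)=-2\log\Big(1+\frac{|y|^2}8\Big),\qquad -\Delta U=e^U,\qquad\int_{\R^2}e^U=8\pi,
\end{equation}
each of height $\sqrt e$ and energy $8\pi e$ \cite{RW,AG,DIP17,DGIP,Thizy}. Sign-changing solutions can also form \emph{towers} of concentric bubbles \cite{GGP,DIP15}. In the disc there are nodal solutions with dihedral symmetry and less energy than the radial tower \cite{GI}. In symmetric domains Battaglia, Ianni and Pistoia \cite{BIP} constructed \emph{clusters}, in which one spike is surrounded by $k=4$ or $5$ spikes of the opposite sign. Recently Wang, Wei, Wu and Zhao \cite{WWWZ} proved bubble tree convergence for general nodal sequences, with Green and Pohozaev relations at the nodes. They showed that symmetric clusters require $3\le k\le5$, and Gladiali and Yang \cite{GY} removed the symmetry assumption; the case $k=3$ is left open there. The two-spike solutions of least nodal energy in the disc are shown to be unique in \cite{CLZ}.

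The following constants describe these clusters and towers (compare \cite{BIP,GY,GGP}). For $k=4,5$ let $\rho=\rho_k:=(k-1)/2$ and
\begin{equation}\label{constants}
b_k:=\sqrt e\,\rho^{-\rho^2/(\rho+1)^2},\qquad \tau_k:=\frac{2\rho\log\rho}{(\rho+1)^2},\qquad \lambda_k:=\frac{(\rho+1)^2b_k^2}{e}.
\end{equation}
Let $\theta=2.0934\ldots$ be the root of $2\log\theta=1+1/\theta$, and $\lr:=(1+\theta)^2e^{-\theta/(1+\theta)}$. Thus
\[
\lambda_4=\tfrac{25}4\big(\tfrac23\big)^{18/25}=4.6676\ldots,\qquad \lambda_5=9\cdot2^{-8/9}=4.8602\ldots,\qquad \lr=4.8640\ldots
\]
Our first result says that in the whole plane there are no other excited levels below $5$. No symmetry is assumed.

\begin{theorem}\label{T1}
One has $E_p\to8\pi e$ as $p\to+\infty$. If $u_p$ are nontrivial solutions of \eqref{P} and $\E_p(u_p)/E_p\to\lambda<5$ along a sequence $p\to+\infty$, then
\[
\lambda\in\{1,\lambda_4,\lambda_5,\lr\}.
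\]
If $\lambda=1$, then $u_p$ is a translate of $\pm Q_p$ for large $p$.
\end{theorem}

So the factor $2+\epsilon_p$ can be replaced by $\lambda_4-o(1)$. This value is sharp, and it belongs to a single solution.

\begin{theorem}[First excited state]\label{T2}
For large $p$ the energy attains its minimum over the sign-changing solutions of \eqref{P}. The minimizer is unique up to sign and isometries of $\R^2$, its symmetry group is that of a square, and its energy is $(\lambda_4+o(1))E_p$.
\end{theorem}

Both statements are part of the following description of the bottom of the energy spectrum.

\begin{theorem}[Classification below five times the ground state energy]\label{T3}
For every $\delta\in(0,\frac1{10})$ there is $p_\delta$ such that, for $p>p_\delta$, problem \eqref{P} has exactly four nontrivial solutions with $\E_p(u)\le(5-\delta)E_p$, up to sign and isometries. They are $Q_p$, two nonradial solutions $u_{4,p}$ and $u_{5,p}$, and the radial solution $u_{{\rm rad},p}$ with one node. As $p\to+\infty$,
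\[
\frac{\E_p(u_{4,p})}{E_p}\to\lambda_4,\qquad\frac{\E_p(u_{5,p})}{E_p}\to\lambda_5,\qquad\frac{\E_p(u_{{\rm rad},p})}{E_p}\to\lr .
\]
With a suitable choice of sign, $u_{k,p}$ attains its maximum exactly at the vertices of a regular $k$-gon and its minimum exactly at the centre. Its symmetry group is that of this polygon. If $r_{k,p}$ is the distance from the centre to the vertices, then
\[
\max u_{k,p}\to b_k,\qquad\min u_{k,p}\to-\rho_kb_k,\qquad\frac4p\log\frac1{r_{k,p}}\to\tau_k .
\]
\end{theorem}

The proof is by compactness, so $p_\delta$ is not explicit.

In Section \ref{S2} we attach a weighted tree to every sequence of bounded energy. Its vertex relations are the whole-plane counterpart of those in \cite[Theorem 1.8]{WWWZ}, and we give a short direct proof. A scale invariant quantity then identifies all trees of energy below $5$. Among them are the trees with two, three or four simple spikes, which we rule out at all mutual distances. The delicate case is the cluster with $k=3$. It is excluded by computing the heights of the spikes from Green's formula and a pointwise decay estimate, as in \cite{DGIP}, but to order $1/p$. In Section \ref{S3} we show that each remaining tree carries exactly one solution.

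\section{Proof of Theorem \ref{T1}}\label{S2}

Let $u=u_p$ be nontrivial solutions with $\E_p(u)\le C$ along a sequence $p\to+\infty$. We pass to subsequences without comment. The positive constants $C,c$ do not depend on $p$ and may change from line to line; in particular powers of $p$ are absorbed in $e^{-cp}$. Solutions are classical and, for fixed $p$, decay exponentially together with their gradients. We identify $\R^2$ with $\mathbb C$ and fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Concentration points}

Let $K=K_0$ and $K_1=-K'$ be the modified Bessel functions, and put
\[
h(s):=sK_1(s),\qquad \kk(z):=K_1(|z|)\frac z{|z|}.
\]
We recall that $K(s)=c_0-\log s+O(s^2|\log s|)$ as $s\to0$, and that this expansion can be differentiated twice. The function $h$ decreases from $1$ to $0$. The function $K_1(s)=\int_0^\infty e^{-s\cosh t}\cosh t\,dt$ is log-convex, and $K_1(s)\sim\sqrt{\pi/(2s)}\,e^{-s}$ at infinity. Green's formula reads
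\begin{equation}\label{green}
u(x)=\frac4p\int K(|x-y|)g(y)\,dy,\qquad g:=\frac p{8\pi}|u|^{p-1}u,
\end{equation}
and $\E_p(u)=8\pi\int ug$. By the Pohozaev identity, $\int u^2=\frac2{p+1}\int|u|^{p+1}\le Cp^{-2}$. Hence
\begin{equation}\label{mass}
\int_{\{|u|\le1/2\}}|g|\to0,\qquad \int_A|g|\le2\int_Aug+o(1)\le C\quad\mbox{for every set }A .
\end{equation}
For a vector field $X\in C^1_c$ we have $\int gX\cdot\nabla u=-\frac1{p+1}\int ug\operatorname{div}X$. We insert \eqref{green} and symmetrize, as in vortex dynamics \cite{Sch}, and obtain
\begin{equation}\label{poh}
\iint\big(X(x)-X(y)\big)\cdot\kk(x-y)\,g(x)g(y)\,dx\,dy=\frac p{2(p+1)}\int ug\operatorname{div}X .
\end{equation}
The kernel on the left is bounded by the Lipschitz constant of $X$.

The concentration points are selected as in \cite{Druet,DIP15}.

\begin{lemma}\label{select}
There are a finite set $I\neq\emptyset$ and critical points $x_i=x_{i,p}$ of $u$, $i\in I$, with the following properties. Set
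\[
u_i:=u(x_i),\qquad\eps_i:=(p|u_i|^{p-1})^{-1/2},\qquad w_i(y):=\frac p{u_i}\big(u(x_i+\eps_iy)-u_i\big),
\]
and $d(x):=\min_i|x-x_i|$, $d_1:=\min\{d,1\}$. Then $|u_i|\to m_i\in(1,\infty)$, $w_i\to U$ in $C^2_{loc}(\R^2)$, $|x_i-x_j|/\eps_i\to\infty$ for $j\ne i$, and
\begin{equation}\label{weak}
\|u\|_\infty\le C,\qquad p|u|^{p-1}d_1^2\le C\quad\mbox{in }\R^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that some points have been chosen and that $p|u|^{p-1}d_1^2$ is not bounded. At the first step $d_1\equiv1$, and this holds because $\|u\|_\infty\ge1$. Let $x$ be a maximum point of this function, and define $\eps$ and $w$ at $x$ as in the statement. Then $d_1(x)/\eps\to\infty$ and $|u(x)|\ge1-o(1)$. Moreover $p|u|^{p-1}\le(1+o(1))\eps^{-2}$ in $B(x,L\eps)$ for each fixed $L$. Splitting \eqref{green} at $|x-y|=\eps$ gives
\[
|u(x)|\le\frac Cp\big(1+|u(x)|\big)\Big(1+\log\frac1\eps\Big).
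\]
Thus $\eps\le e^{-cp}$ and $\liminf|u(x)|>1$. The function $w$ solves
\begin{equation}\label{weq}
-\Delta w=\Big|1+\frac wp\Big|^{p-1}\Big(1+\frac wp\Big)-p\eps^2\Big(1+\frac wp\Big),
\end{equation}
with $w(0)=0$. On compact sets $w\le o(1)$ and the right-hand side is bounded. By Harnack's inequality $w$ converges in $C^2_{loc}$ to a solution of Liouville's equation with maximum $0$ at the origin. Since
\[
8\pi\int_{B(x,L\eps)}ug=u(x)^2\int_{B(0,L)}|1+w/p|^{p+1},
\]
the limit has finite mass and $u(x)$ is bounded. By the classification of such solutions \cite{CL}, the limit is $U$. We move $x$ by $o(\eps)$ to the nearby critical point of $u$.

For each earlier point we have $|x-x_i|/\eps\to\infty$. We also have $|x-x_i|/\eps_i\to\infty$, since otherwise $p|u(x)|^{p-1}d_1(x)^2$ would be bounded. So each step adds at least $8\pi$ to the energy, and the process stops. The first step gives the bound on $\|u\|_\infty$.
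\end{proof}

\begin{lemma}\label{osc}
For $x,x'$ different from the points $x_i$,
\begin{align}
|u(x)|&\le\frac Cp\Big(1+\log\frac1{d_1(x)}\Big),\label{osca}\\
|u(x)-u(x')|&\le\frac Cp\log\Big(2+\frac{|x-x'|}{\min\{d_1(x),d_1(x')\}}\Big),\label{oscb}\\
|u(x)|&\le\frac Cp\,e^{-d(x)/2}\qquad\mbox{if }d(x)\ge1.\label{oscc}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{weak}, $|g|\le Cd_1(x)^{-2}$ in $B(x,d_1(x)/2)$. We use this bound in \eqref{green} near $x$, and \eqref{mass} elsewhere, to get \eqref{osca}. Let $a=\min\{d_1(x),d_1(x')\}$. The same splitting with the discs of radius $a/2$ about $x$ and $x'$ gives \eqref{oscb}, because $|K(s)-K(s')|\le|\log(s/s')|$. In $\{d>1\}$ we have $|u|^{p-1}\le3/4$, so $-\Delta|u|+\frac14|u|\le0$. Comparison with $\frac Cp\sum_ie^{-|x-x_i|/2}$ gives \eqref{oscc}.
\end{proof}

\begin{lemma}\label{gap}
Let $s=s_p\to0$ be such that $\int_{\{s/L<|x-x_i|<Ls\}}ug\to0$ for every $L>1$. Then
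\[
\Big(\int_{B(x_i,s)}g\Big)^2=\int_{B(x_i,s)}ug+o(1).
\]
\end{lemma}

\begin{proof}
Take $X=(x-x_i)\chi(|x-x_i|/s)$ in \eqref{poh}. By \eqref{mass} the annulus contributes $o(1)$. The kernel is $1+o(1)$ if both points lie in $B(x_i,s/L)$. It is $O(L^{-2})$ if one lies there and the other lies outside $B(x_i,Ls)$. It vanishes if both lie outside $B(x_i,Ls)$ and $L\ge2$. Let $p\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{The limit tree}

We measure a length $s$ by its \emph{level} $\frac4p\log^+\frac1s$. The level of $\eps_i$ tends to $t_i:=\log m_i^2>0$. Let $t_{ij}$ be the limit of the level of $|x_i-x_j|$, with $t_{ii}=\infty$. Then $t_{ij}\le\min\{t_i,t_j\}$ for $i\ne j$, and $t_{il}\ge\min\{t_{ij},t_{jl}\}$. We form a rooted tree $\mathcal T$ from the segments $\{i\}\times[0,t_i]$ by identifying $(i,t)$ with $(j,t)$ when $t\le t_{ij}$.

\begin{proposition}\label{tree}
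There is a continuous function $v$ on $\mathcal T$, vanishing at the root, with $|v|\le e^{t/2}$ and $v(i,t_i)=\lim u_i$. The set of \emph{contact points}, where $|v|=e^{t/2}$, is finite. Take as vertices the root, the branch points and the contact points. Then $v$ is affine on each edge, and the slopes $\sigma=dv/dt$ have the following properties.
\begin{itemize}
\item[(i)] On each closed edge, $\sigma^2\ge e^t$.
\item[(ii)] At a vertex other than the root, with incoming slope $\sigma$ and outgoing slopes $\sigma_j$,
\begin{equation}\label{vertex}
\sigma^2-\sum_j\sigma_j^2=v\Big(\sigma-\sum_j\sigma_j\Big).
\end{equation}
If the vertex is not a contact point, then $\sigma=\sum\sigma_j$ and $\sigma^2=\sum\sigma_j^2$.
\item[(iii)] $\E_p(u)\to8\pi\sum\sigma^2$, where the sum runs over the edges leaving the root.
\item[(iv)] If $x=x_p$ satisfies $d(x)=|x-x_i|$ and the level of $d(x)$ tends to $t\le t_i$, then $u(x)\to v(i,t)$.
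\item[(v)] At a leaf $\sigma=v$, and only one of the segments ends there.
\end{itemize}
\end{proposition}

\begin{proof}
For $t>0$ let $B_i(t):=B(x_i,e^{-pt/4})$. By Helly's theorem we may assume that the limits
\[
\sigma_i(t):=\lim\int_{B_i(t)}g,\qquad F_i(t):=\lim\int_{B_i(t)}ug
\]
exist for all $t>0$. The first has bounded variation and the second is nonincreasing. Both vanish for $t>t_i$, while $F_i\ge m_i^2$ for $t<t_i$. By Lemma \ref{gap}, $F_i=\sigma_i^2$ at the continuity points of $F_i$.

The $t$-derivative of the mean of $u$ over $\partial B_i(t)$ is $\int_{B_i(t)}(g-\frac p{8\pi}u)$. So these means converge to a Lipschitz function $v_i$ with $v_i'=\sigma_i$ a.e.\ and $v_i=\lim u_i$ on $[t_i,\infty)$. If $t$ is none of the $t_{ij}$, then $d\ge\frac12e^{-pt/4}$ on $\partial B_i(t)$. Hence \eqref{osca} and \eqref{weak} give $v_i(0)=0$ and $|v_i|\le e^{t/2}$. For $t<t_{ij}$ we have $\sigma_i=\sigma_j$ a.e., so the $v_i$ define a function $v$ on $\mathcal T$.

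On $(0,t_i]$ the one-sided derivatives of $v_i$ from within the segment have modulus at least $m_i\ge e^{t/2}$, whereas $e^{t/2}$ has slope $\frac12e^{t/2}$. So the contact points are isolated, and hence finite in number.

Fix $t\in(0,t_i]$. In $\{j:t_{ij}\ge t\}$ choose a set $J$ of representatives for the equivalence relation $t_{jl}>t$. For small $\eta>0$ consider
\[
A:=B_i(t-\eta)\setminus\bigcup_{j\in J}B_j(t+\eta).
\]
For large $p$ the removed discs are disjoint and contained in $B_i(t-\eta)$, and $d\ge\frac12e^{-p(t+\eta)/4}$ on $A$. By \eqref{oscb},
\begin{equation}\label{onA}
u=v_i(t)+O(\eta)+o(1)\quad\mbox{on }A .
\end{equation}
This proves (iv) for $t>0$; the case $t=0$ is \eqref{osca}. We multiply \eqref{onA} by $g$, integrate, and let $p\to\infty$ and $\eta\to0$:
\[
F_i(t-)-\sum_{j\in J}F_j(t+)=v_i(t)\Big(\sigma_i(t-)-\sum_{j\in J}\sigma_j(t+)\Big).
\]
This is \eqref{vertex}. If $|v_i(t)|<e^{t/2}$ and $\eta$ is small, then \eqref{onA} and $|A|\le\pi e^{-p(t-\eta)/2}$ give $\int_A|g|\to0$. So the slope is constant on each edge, and (i) and (ii) follow.

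For small $t$, \eqref{osca} gives $|u|\le1/2$ outside $\bigcup_iB_i(t)$, and (iii) follows from \eqref{mass}. At a leaf $(i,t_i)$, \eqref{vertex} gives $\sigma=v$, that is, $F_i(t_i-)=m_i^2$. A second segment ending there would give $F_i(t_i-)\ge2m_i^2$. This proves (v).
\end{proof}

\subsection{Trees of low energy}

The quantity
\[
\kappa:=\sigma^2\exp\Big(\frac v\sigma-t-1\Big)
\]
is constant along each edge. On an edge leaving the root it equals $\sigma^2/e$, so that
\begin{equation}\label{sumkappa}
\frac{\E_p(u)}{8\pi e}\to\sum_{\text{edges leaving the root}}\kappa .
\end{equation}
We call an edge \emph{simple} if it ends at a leaf. Its \emph{children} are the edges leaving its end point.

\begin{lemma}\label{kappa}
Simple edges have $\kappa=1$, and all other edges have $\kappa\ge1.49$. Suppose that an edge is not simple, that $v/\sigma>0$ at its end point, and that $\kappa<5$. Then all its children are simple, and one of the following holds.
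\begin{itemize}
\item[(a)] The end point is a contact point. There is one child, of slope $-\theta v$. Moreover $\sigma=(1+\theta)v$ and $\kappa=\lr$.
\item[(b)] The end point is not a contact point. For $k=4$ or $5$ there are $k$ children of slope $\sigma/(\rho_k+1)$ and one of slope $-\rho_k\sigma/(\rho_k+1)$. Moreover $v/\sigma=\tau_k$ and $\kappa=\lambda_k$.
\end{itemize}
\end{lemma}

\begin{proof}
For simple edges $\kappa=1$ by (v). We argue by induction starting from the leaves. Changing the sign of $v$, we may assume $\sigma>0$. Below $v$ and $t$ are evaluated at the end point, and $\sigma_j,\kappa_j$ refer to the children.

\emph{The end point is a contact point.} The constraint $|v|\le e^{t/2}$ and (i) force $v>0$, $s:=\sigma/v\ge1$ and $s_j:=-\sigma_j/v\ge1$. By \eqref{vertex},
\[
s^2-s=\sum_j(s_j^2+s_j),\qquad\kappa=s^2e^{1/s-1},\qquad\kappa_j=s_j^2e^{-1/s_j-1}.
\]
These expressions for $\kappa$ and $\kappa_j$ are increasing in $s$ and $s_j$. Since $\kappa_j\ge1$, we have $s_j\ge\theta$, with equality exactly for a simple child. Two children would give $s>4$ and $\kappa>7$. A single child which is not simple has $s_1>2.2$, so that $s=s_1+1>3.2$ and $\kappa>5.1$. The remaining case is (a).

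\emph{The end point is not a contact point.} Put $y:=v/\sigma$ and $\alpha_j:=\sigma_j/\sigma$. By (i) and (ii),
\begin{equation}\label{free}
\sum\alpha_j=\sum\alpha_j^2=1,\qquad\frac y{\alpha_j}\le1,\qquad\kappa_j=\kappa\,\alpha_j^2e^{y/\alpha_j-y}.
\end{equation}
There are at least two children, so $0<|\alpha_j|<1$. Hence at least two of the $\alpha_j$ are positive and at least one is negative. If $\alpha_j>0$, then $y/\alpha_j-y\le1-\alpha_j$, and so
\begin{equation}\label{gain}
\kappa\ge\kappa_j\,\alpha_j^{-2}e^{\alpha_j-1}.
\end{equation}
The factor $\alpha^{-2}e^{\alpha-1}$ decreases to $1$ on $(0,1]$. Some positive $\alpha_j$ is at most $2^{-1/2}$, and this gives $\kappa\ge1.49$.

Now let $y>0$ and $\kappa<5$. If $\alpha_l<0$, then $1\le\kappa_l<5\alpha_l^2$ by \eqref{free}. So every positive $\alpha_j$ satisfies $\alpha_j^2<4/5$. The corresponding child has $\kappa_j<5$ and $v/\sigma_j>0$ along its whole length. If it were not simple, induction would give $\kappa_j\ge\lambda_4$, and \eqref{gain} would give $\kappa>5.2$. So all children of positive slope are simple. The function $\alpha^2e^{y/\alpha}$ is increasing for $\alpha\ge y$, so they all have the same $\alpha_j=:1/S$.

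Let $k$ be their number and $z:=yS\in(0,1]$. Write $\alpha_l=-\varrho_l/S$ for the other children. Then \eqref{free} becomes
\[
S=k-\sum\varrho_l,\quad S^2-S=\sum(\varrho_l^2+\varrho_l),\quad\kappa=S^2e^{-z+z/S},\quad\log\kappa_l=2\log\varrho_l-z\Big(1+\frac1{\varrho_l}\Big).
\]
From $\kappa_l\ge1$ we get $\varrho_l>1$. Since $2\log\varrho\le\varrho-1/\varrho$ for $\varrho\ge1$, we even get $\varrho_l\ge1+z$. With two or more negative children we would have $S>2$ and
\[
S^2>2+2(1+z)(2+z)>5+5(e-1)z\ge5e^z,
\]
and hence $\kappa>5$. So there is exactly one. Then $S=\varrho+1$ and $k=2\varrho+1\ge4$.

If $k\ge6$, then $\kappa\ge S^2e^{1/S-1}\ge\frac{49}4e^{-5/7}>5$. If $k=4$ or $5$, eliminating $z$ gives $\kappa=\lambda_k\kappa_l^{\varrho^2/S^2}$. As $\lambda_4\cdot1.49^{9/25}>5.3$, the negative child is simple too. Then $y=z/S=\tau_k$, and (b) holds.
\end{proof}

Assume from now on that $\lim\E_p(u)<40\pi e$. On an edge leaving the root $v/\sigma=t$. Since $\lambda_4>4$, \eqref{sumkappa} and Lemma \ref{kappa} leave the following possibilities, up to the sign of $u$. Whenever $(i,t_i)$ is a leaf we write $\sigma_i:=\lim u_i$.
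\begin{itemize}
\item[(S)] \emph{Simple spikes.} Here $|I|\le4$, $\sigma_i=\pm\sqrt e$ and $t_{ij}=0$ for $i\neq j$. The energy tends to $8\pi e|I|$.
\item[(P$_k$)] \emph{A cluster}, with $k=4$ or $5$. Here $I=\{0,\dots,k\}$, $\sigma_0=-\rho_kb_k$, $\sigma_1=\dots=\sigma_k=b_k$ and $t_{ij}=\tau_k$ for $i\ne j$. The energy tends to $8\pi e\lambda_k$.
\item[(T)] \emph{A tower.} The tree is one segment $\{0\}\times[0,t_0]$. It has a contact point at $t_*=1/(1+\theta)$, where $v=m:=e^{t_*/2}$, and $\sigma_0=-\theta m$. The energy tends to $8\pi e\lr$.
\end{itemize}

\subsection{Heights and positions of the spikes}

Let $R:=e^{\gamma p}$, where $\gamma>0$ is small. The next estimate corresponds to the one proved in \cite{DIP17} for positive solutions.

\begin{lemma}\label{decay}
If $(i,t_i)$ is a leaf and $\gamma$ is small enough, then for $|y|\le R$
\[
1+\frac{w_i}p\ge\frac12,\qquad|w_i|\le C\log(2+|y|),\qquad\Big(1+\frac{w_i}p\Big)^{p-1}\le\frac C{(1+|y|)^3}.
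\]
\end{lemma}

\begin{proof}
Since $t_{ij}<t_i$ for $j\neq i$, we may assume that $\eps_iR^3\le\min\{1,|x_i-x_j|\}$. Then \eqref{oscb} gives the second bound, and hence the first for small $\gamma$. It also shows that the oscillation of $w_i$ on the circles $|y|=s\le R$ is bounded. By \eqref{weq} and $w_i\to U$, the mean $\bar w(s)$ over these circles satisfies $-2\pi s\bar w'(s)\ge7\pi$ for $C\le s\le R$. So $w_i\le C-\frac72\log(1+|y|)$, and the third bound follows from $1+a\le e^a$.
\end{proof}

In the rest of this section we assume (S) with $|I|\ge2$, or (P$_k$). Put $\ell:=\min_{i\ne j}|x_i-x_j|$. All the $t_{ij}$ with $i\ne j$ are equal, so we may assume that $\eps_iR^3\le\min\{1,\ell\}$ for all $i$. Define the \emph{cores} $\Omega_i:=B(x_i,\eps_iR)$ and their complement $\Omega_*:=\R^2\setminus\bigcup\Omega_i$. The only contact points are the leaves. Hence Proposition \ref{tree}(iv) gives $|u|\le(1-c)d^{-2/p}$ in $\Omega_*\cap\{d\le1\}$. Together with \eqref{oscc} this yields
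\begin{equation}\label{outer}
|u|^{p-1}\le e^{-cp}\omega\quad\mbox{in }\Omega_*,\qquad\mbox{where }\ \omega:=d^{-2}e^{-8d},\qquad\int_{\Omega_*}\omega\le Cp .
\end{equation}
In $\Omega_i$ we have $g\,dx=\frac{u_i}{8\pi}f_i(y)\,dy$, where $f_i:=(1+w_i/p)^p$ for $|y|<R$ and $f_i:=0$ elsewhere. Set
\[
M_i:=\frac1{8\pi}\int f_i,\qquad L_i:=\frac1{8\pi}\int f_i\log|y|,\qquad q_i:=\int_{\Omega_i}g=u_iM_i .
\]

\begin{lemma}\label{reduced}
One has $M_i=1-\frac3p+o(\frac1p)$ and $L_i\to\frac12\log8$. Moreover
\begin{gather}
u_i=q_i\Big(\frac{p-1}p\log u_i^2+\frac{2\log p+4c_0}p\Big)-\frac4pu_iL_i+\frac4p\sum_{j\ne i}q_jK(|x_i-x_j|)+O(e^{-cp}),\label{H}\\
\sum_{j\ne i}q_j\,\kk(x_i-x_j)=O\big(e^{-cp}K_1(\ell)\big).\label{F}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{decay} and dominated convergence, $M_i\to1$, $L_i\to\frac12\log8$ and $\frac1{8\pi}\int w_if_i\to\frac1{8\pi}\int Ue^U=-2$. Take $X=(x-x_i)\chi(|x-x_i|/(\eps_iR^2))$ in \eqref{poh}. The kernel is bounded. It equals $1+O(e^{-cp})$ on $\Omega_i\times\Omega_i$ and is $O(e^{-cp})$ on the other products of cores. Using \eqref{outer} we get
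\[
M_i^2=\frac p{p+1}\Big(M_i+\frac1{8\pi p}\int w_if_i\Big)+O(e^{-cp}),
\]
which gives the expansion of $M_i$.

Next we evaluate \eqref{green} at $x_i$. Up to errors $O(e^{-cp})$, the kernel equals $c_0-\log\eps_i-\log|y|$ on $\Omega_i$ and $K(|x_i-x_j|)$ on $\Omega_j$, and $\Omega_*$ does not contribute. Since $-\log\eps_i=\frac{p-1}4\log u_i^2+\frac12\log p$, this is \eqref{H}.

Finally let $\chi_i(x):=\chi(4|x-x_i|/\ell)$. Taking for $X$ the product of $\chi_i$ and a constant vector, we get
\begin{equation}\label{force}
\iint\big(\chi_i(x)-\chi_i(y)\big)\kk(x-y)g(x)g(y)\,dx\,dy=\frac p{2(p+1)}\int ug\nabla\chi_i .
\end{equation}
The kernel and $\nabla\chi_i$ are $O(1/\ell)$. By \eqref{outer}, the set $\{d\ge\ell/4\}$ contributes $O(e^{-cp}e^{-\ell}/\ell)=O(e^{-cp}K_1(\ell))$ to both sides. What remains on the left is
\[
2\sum_{j\ne i}\int_{B(x_i,\ell/4)}\int_{B(x_j,\ell/4)}\kk(x-y)g(x)g(y)\,dy\,dx .
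\]
For $|z|\ge\ell$ and $|\xi|\le\ell/2$ we have $|\kk(z+\xi)-\kk(z)|\le C|\xi|e^{|\xi|}K_1(\ell)/\min\{1,\ell\}$. By the choice of $\gamma$ and \eqref{outer}, $\int_{\{d<\ell/4\}}|g|\,d\,e^d\le e^{-cp}\min\{1,\ell\}$. So the last sum equals $2q_i\sum_{j\neq i}q_j\kk(x_i-x_j)+O(e^{-cp}K_1(\ell))$, and \eqref{F} follows.
\end{proof}

\begin{lemma}\label{polygon}
Suppose that $\ell\to0$, as is always the case in {\rm(P$_k$)}. In case {\rm(S)} one then has, up to sign and labelling, $I=\{0,1,2,3\}$ and $-\sigma_0=\sigma_1=\sigma_2=\sigma_3=\sqrt e$; we set $k=3$. In all cases the points $(x_j-x_0)/\ell$, $j=1,\dots,k$, converge to the vertices of a regular $k$-gon centred at $0$.
\end{lemma}

\begin{proof}
Let $I'$ be the set of indices of the points at distance $O(\ell)$ from a closest pair. After a translation and division by $\ell$ these points converge to distinct $\zeta_i\in\mathbb C$. By \eqref{F},
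\[
\sum_{j\in I'\setminus\{i\}}\frac{\sigma_j}{\zeta_i-\zeta_j}=0,\qquad i\in I' .
\]
Multiplying by $\sigma_i\zeta_i$ and summing, we get $\sum_{i<j}\sigma_i\sigma_j=0$, with $i,j\in I'$.

In case (S) this says that $|I'|$ is the square of the sum of the signs. So $|I'|=4$ and exactly three signs agree. In case (P$_k$) it says that $I'$ consists of $0$ and $k'$ other indices, with $(k'-1)/2=\rho_k$. So $I'=I$.

We now use the classical polynomial method of Stieltjes. Put $\zeta_0=0$ and $P(z)=\prod_{j=1}^k(z-\zeta_j)$. The equations for $i\ge1$ say that $zP''-(k-1)P'$ vanishes at $\zeta_1,\dots,\zeta_k$. This polynomial has degree at most $k-2$, so it vanishes identically. Hence $P(z)=z^k+\mbox{const}$.
\end{proof}

\subsection{Two, three or four spikes cannot occur}

\begin{lemma}\label{yukawa}
Let $2\le n\le4$. There are no distinct points $z_1,\dots,z_n\in\R^2$ and signs $s_j=\pm1$ such that $\sum_{j\ne i}s_j\kk(z_i-z_j)=0$ for all $i$.
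\end{lemma}

\begin{proof}
Suppose that the points lie on a line, in this order. Since $K_1$ is decreasing, the equation at $z_1$ forces $n=4$ and $s_3=s_4=-s_2$. The equation at $z_4$ then forces $s_1=s_2$. But now the three terms of the equation at $z_2$ point in the same direction.

If all the points but one lie on a line, the normal component of the equation at a point of that line is not zero.

So $n=4$ and no three points are collinear. Up to a factor there is a unique relation $\sum a_jz_j=0$ with $\sum a_j=0$, and all $a_j\ne0$. Put $r_{ij}=|z_i-z_j|$ and $G_{ij}=G(r_{ij})$, where $G(r)=K_1(r)/r$. The equation at $z_i$ is an affine relation, so $s_is_jG_{ij}=c_ia_j$ for $j\ne i$. By symmetry in $i,j$ we can normalize $a$ so that
\[
G_{ij}=|a_i||a_j| .
\]
(These are Dziobek's relations from the theory of central configurations.)

Suppose that $z_4$ lies inside the triangle $z_1z_2z_3$. Its barycentric coordinates are $\beta_j=|a_j/a_4|<1$, and $G_{ij}=\beta_jG_{i4}$ for distinct $i,j\le3$. So $r_{ij}>r_{i4}$. Since $r^2G(r)=h(r)$ is decreasing, it follows that $\beta_jr_{ij}^2<r_{i4}^2$. We multiply by $\beta_i$ and add the cases $(i,j)=(1,2),(2,3),(3,1)$. This contradicts the identity $\sum_{i<j\le3}\beta_i\beta_jr_{ij}^2=\sum_{i\le3}\beta_ir_{i4}^2$.

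Otherwise we may assume that $z_1z_2z_3z_4$ is a convex quadrilateral. Then $|a_1|+|a_3|=|a_2|+|a_4|$, and we can label the points so that $|a_1|\ge|a_3|$ and $|a_2|\ge|a_4|$. It follows that $|a_1|\ge|a_4|$ and $|a_2|\ge|a_3|$, so
\[
G_{12}\ge\max\{G_{13},G_{24}\},\qquad G_{12}G_{34}=G_{13}G_{24}.
\]
As $\log G$ is convex and decreasing, $r$ is a convex function of $\log G$. Hence $r_{12}+r_{34}\ge r_{13}+r_{24}$. But the diagonals of a convex quadrilateral are together strictly longer than two opposite sides.
\end{proof}

\begin{proposition}\label{nofew}
In case {\rm(S)}, $|I|=1$.
\end{proposition}

\begin{proof}
Suppose that $|I|\ge2$. We distinguish three cases.

\emph{Case 1: $\ell$ has a finite positive limit.} By \eqref{F}, the points at bounded distance from a closest pair converge, after a translation, to a configuration excluded by Lemma \ref{yukawa}.

\emph{Case 2: $\ell\to\infty$.} Join $i$ and $j$ if $|x_i-x_j|-\ell$ stays bounded. The ratio $K_1(|x_i-x_j|)/K_1(\ell)$ has a positive limit for joined pairs, and tends to $0$ for the others. Take a connected component with at least two vertices. After a translation and division by $\ell$ its points converge to distinct points, and joined points are at distance one. By \eqref{F}, at each of them the unit vectors towards the neighbours satisfy a linear relation with no zero coefficient. An extreme point of the convex hull therefore has at least three neighbours: one is impossible, and two would lie in opposite directions. So the component consists of four points, not on a line. At least three are extreme, hence all six distances equal one. This is impossible in the plane.

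\emph{Case 3: $\ell\to0$.} Lemma \ref{polygon} applies with $k=3$. Put $r_{ij}=|x_i-x_j|$ and $\Lambda=\log(1/\ell)$, so that $\Lambda\to\infty$, $\Lambda=o(p)$ and $K(r_{ij})=\Lambda+O(1)$. We divide \eqref{H} by $q_i$ and use $M_i=1+O(1/p)$:
\[
\log q_i^2=1-\frac{2\log p}p-\frac{4\Lambda}p\Big(\sum_{j\ne i}\frac{\sigma_j}{\sigma_i}+o(1)\Big).
\]
The sum equals $-3$ for $i=0$ and $1$ for $i=1,2,3$. Therefore
\[
|q_0|\ge q_i+c\Lambda/p,\qquad i=1,2,3 .
\]
On the other hand, take the scalar product of \eqref{F} with $q_i(x_i-x_0)$ and sum over $i$. This gives $\sum_{i<j}q_iq_jh(r_{ij})=O(e^{-cp})$. We count the indices $1,2,3$ cyclically. Then $r_{i,i+1}>r_{0i}$, and since $h$ is decreasing,
\[
\sum_{i<j}q_iq_jh(r_{ij})\le\sum_{i=1}^3q_ih(r_{0i})\big(q_{i+1}-|q_0|\big)\le-c\Lambda/p .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $\phi\in H^1(\R^2)\setminus\{0\}$ put
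\[
\mathcal S_p(\phi):=p\big(\|\phi\|_{H^1}/\|\phi\|_{p+1}\big)^{2(p+1)/(p-1)} .
\]
It is standard that $\min\mathcal S_p=E_p$. A sign-changing solution satisfies $\E_p(u)=\mathcal S_p(u^+)+\mathcal S_p(u^-)\ge2E_p$. Let
\begin{equation}\label{psi}
\psi_t(x):=\min\Big\{t,\frac4p\log^+\frac1{|x|}\Big\}.
\end{equation}
Then $p\|\psi_1\|_{H^1}^2\to8\pi$ and $\liminf\|\psi_1\|_{p+1}\ge e^{-1/2}$, so $\limsup E_p\le8\pi e$. The opposite bound follows from \eqref{sumkappa} and $\kappa\ge1$.

A sequence as in the statement therefore has a subsequence of type (S), (P$_4$), (P$_5$) or (T). By Proposition \ref{nofew}, $\lambda$ equals $1$, $\lambda_4$, $\lambda_5$ or $\lr$ respectively. If $\lambda=1$, then $u_p$ does not change sign for large $p$, so it is a translate of $\pm Q_p$ by \cite{GNN,Kwong}.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S3}

We shall use the following well-known fact twice:
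\begin{equation}\label{nondeg}
-\Delta\eta=e^U\eta\ \mbox{ in }\R^2,\quad|\eta|\le C(1+|y|),\quad\eta(0)=0,\quad\nabla\eta(0)=0\qquad\Longrightarrow\qquad\eta\equiv0 .
\end{equation}
Indeed the $n$-th Fourier coefficient of $\eta$ is a multiple of $|y|^n\big(n+\frac{8-|y|^2}{8+|y|^2}\big)$. The growth bound removes $n\ge2$, and the conditions at the origin remove $n=0,1$.

\subsection{Uniqueness of the clusters}

Local uniqueness of well separated positive spikes in bounded domains was proved in \cite{GILY}. Here the spikes collapse, and the size of the cluster is fixed only through their heights. We compare two solutions after aligning their cores by a change of variables.

Let $u$ be of type (P$_k$). By Lemma \ref{polygon} we can apply an isometry and relabel the points so that
\begin{equation}\label{normal}
x_j=r\zeta_j,\qquad r>0,\qquad\zeta_0=0,\quad\zeta_1=1,\qquad\zeta_j\to e^{2\pi{\rm i}(j-1)/k}\quad(j\ge1).
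\end{equation}

\begin{proposition}\label{unique}
Let $u$ and $\tilde u$ be two sequences of type {\rm(P$_k$)}, with the same exponents, both normalized by \eqref{normal}. Then $u=\tilde u$ and $x_j=\tilde x_j$ for all $j$, for large $p$.
\end{proposition}

\begin{proof}
Objects associated with $\tilde u$ carry a tilde, and we use the same $R$ for both sequences. Let $t=\frac4p\log\frac1r$ and
\[
\ba:=(\zeta_2,\dots,\zeta_k,u_0,\dots,u_k,t),\qquad\Theta:=|\ba-\tilde\ba| .
\]
The vectors $\ba$ and $\tilde\ba$ have the same limit.

\emph{Step 1: the reduced system.} With $q_j=u_jM_j$, define
\begin{align*}
\Psi^H_i&:=u_i-q_i\Big(\frac{p-1}p\log u_i^2+\frac{2\log p+4c_0}p\Big)+\frac4pu_iL_i-\sum_{j\ne i}q_j\Big(t+\frac4p\big(c_0-\log|\zeta_i-\zeta_j|\big)\Big),\\
\Psi^F_i&:=\sum_{j\ne i}\frac{q_iq_j}{\bar\zeta_i-\bar\zeta_j}.
\end{align*}
This is a function $\Psi_p$ of $(\ba,M,L/p)$. Let $\mathcal R$ and $\tilde{\mathcal R}$ be its values for $u$ and $\tilde u$. By Lemma \ref{reduced} both are $O(e^{-cp})$. Near the limit point $\Psi_p$ converges in $C^1$. For $M=1$ and $L/p=0$, writing $\sigma_i$ for the variable $u_i$ and $\Sigma=\sum\sigma_j$, the limit is
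\[
\Psi_i^H=\sigma_i(1+t-\log\sigma_i^2)-t\Sigma,\qquad\Psi^F_i=\sum_{j\ne i}\frac{\sigma_i\sigma_j}{\bar\zeta_i-\bar\zeta_j}.
\]

We claim that its differential in $\ba$ is injective at the limit point. Let $(\dot\zeta,\dot\sigma,\dot t)$ be in the kernel. Subtracting the equations $\dot\Psi^H_i=0$ for $i\ge1$ from one another gives $\dot\sigma_1=\dots=\dot\sigma_k$, because $t-1-\log\sigma_1^2<0$. The identity $\sum_i\bar\zeta_i\Psi_i^F=\sum_{i<j}\sigma_i\sigma_j$ then gives $\dot\sigma_0=-\rho_k\dot\sigma_1$. So $\dot\sigma=\mu\sigma$ for some $\mu\in\R$. Differentiating $\Psi^H_i/\sigma_i$, we find
\[
\dot t\,(1-\Sigma/\sigma_i)=2\mu\qquad\mbox{for }i=0,1 .
\]
As $\Sigma\ne0$ and $\sigma_0\ne\sigma_1$, this forces $\dot t=\mu=0$. Finally let $P$ be as in the proof of Lemma \ref{polygon}. The equations $\dot\Psi^F_i=0$ say that $z\dot P''-(k-1)\dot P'$ vanishes at $\zeta_1,\dots,\zeta_k$, hence identically. Since $\deg\dot P\le k-1$, the polynomial $\dot P$ is constant, and $\dot P(1)=0$ because $\zeta_1$ is fixed. So $\dot\zeta=0$, and the claim is proved.

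It follows that
\begin{equation}\label{inv}
\Theta\le C\Big(|M-\tilde M|+\frac{|L-\tilde L|}p+|\mathcal R-\tilde{\mathcal R}|\Big).
\end{equation}
By Lemma \ref{reduced}, $p\Theta\to0$. Consequently
\[
\Big|\frac{\tilde r}r-1\Big|+\Big|\frac{\tilde\eps_i}{\eps_i}-1\Big|+\frac{|\tilde x_i-x_i|}r\le Cp\Theta=o(1).
\]

\emph{Step 2: alignment.} With $\chi_i$ as in \eqref{force}, put
\[
\Phi(x):=x+\sum_i\chi_i(x)\Big[\tilde x_i-x_i+\Big(\frac{\tilde\eps_i}{\eps_i}-1\Big)(x-x_i)\Big].
\]
Then $|D\Phi-{\rm Id}|\le Cp\Theta$, so $\Phi$ is a diffeomorphism. It maps $x_i+\eps_iy$ to $\tilde x_i+\tilde\eps_iy$ for $|y|\le R$, and it maps $\Omega_*$ onto $\tilde\Omega_*$. Since $s|K'(s)|+s^2|K''(s)|\le C$,
\begin{equation}\label{kernels}
\big|K(|\Phi x-\Phi y|)-K(|x-y|)\big|+|x-y|\,\big|\kk(\Phi x-\Phi y)-\kk(x-y)\big|\le Cp\Theta .
\end{equation}
Define
\[
\hat u:=\tilde u\circ\Phi,\qquad\hat g:=(\tilde g\circ\Phi)\det D\Phi,\qquad N:=\Theta+\|u-\hat u\|_\infty .
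\]
We have $\tilde\omega\circ\Phi\le C\omega$. So \eqref{outer} and the mean value theorem give
\begin{equation}\label{outerdiff}
|g|+|\hat g|\le e^{-cp}\omega,\qquad|g-\hat g|\le e^{-cp}N\omega\qquad\mbox{in }\Omega_* .
\end{equation}

\emph{Step 3: the cores.} Let $\eta:=w_i-\tilde w_i$. Then $\eta(0)=0$, $\nabla\eta(0)=0$ and $|\eta|\le CpN$ in $B(0,R)$. By \eqref{weq} and Lemma \ref{decay},
\[
-\Delta\eta=W\eta+O(R^{-5}N),\qquad0\le W\le C(1+|y|)^{-3},
\]
and $W\to e^U$ locally uniformly. We claim that
\[
\nu:=\sup_{|y|\le R}\frac{|\eta(y)|}{(1+|y|)^{1/2}}\le R^{-1/4}N .
\]
Write
\[
\eta(y)=\frac1{2\pi}\int_{B(0,R)}\log\frac{|z|}{|y-z|}\,(-\Delta\eta)(z)\,dz+H(y).
\]
The integral is at most $C\nu\log(2+|y|)+R^{-2}N$ in absolute value. The function $H$ is harmonic, with $H(0)=0$ and $|H|\le Cp^2N$. Hence $|H(y)|\le Cp^2N|y|/R$. If the claim failed along a subsequence, we would have
\[
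\frac{|\eta(y)|}\nu\le C\log(2+|y|)+o(1)(1+|y|)^{1/2}\qquad\mbox{in }B(0,R).
\]
The supremum defining $\nu$ would then be attained in a bounded set. So $\eta/\nu$ would converge in $C^1_{loc}$ to a nonzero function, contradicting \eqref{nondeg}.

The claim gives
\begin{equation}\label{corediff}
|f_i-\tilde f_i|\le e^{-cp}N(1+|y|)^{-5/2},\qquad|M-\tilde M|+|L-\tilde L|\le e^{-cp}N .
\end{equation}
Together with \eqref{outerdiff}, this shows that $\|g-\hat g\|_1\le CN$. Now subtract $\hat u(x)=\frac4p\int K(|\Phi x-\Phi y|)\hat g(y)\,dy$ from \eqref{green}. Uniformly in $x$,
\[
\int K(|x-x_i-\eps_iy|)(1+|y|)^{-5/2}dy\le Cp,\qquad\int_{\Omega_*}K(|x-y|)\,\omega(y)\,dy\le Cp^2 .
\]
So \eqref{kernels}, \eqref{outerdiff} and \eqref{corediff} give $\|u-\hat u\|_\infty\le C\Theta+e^{-cp}N$. Therefore
\begin{equation}\label{NTheta}
N\le C\Theta .
\end{equation}

\emph{Step 4: the remainders.} Green's formula at $x_i$ and \eqref{force} give the exact expressions
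\begin{align*}
\frac p4\mathcal R^H_i&=\int_{\Omega_i}\big[K(|x-x_i|)-c_0+\log|x-x_i|\big]g\\
&\quad+\sum_{j\ne i}\int_{\Omega_j}\big[K(|x-x_i|)-c_0+\log|x_i-x_j|\big]g+\int_{\Omega_*}K(|x-x_i|)\,g,\\
\mathcal R^F_i&=\sum_{j\ne i}\iint_{\Omega_i\times\Omega_j}\Big[\frac1{\bar\zeta_i-\bar\zeta_j}-r\kk(x-y)\Big]g(x)g(y)\\
&\quad-\frac r2\iint_{\{x\in\Omega_*\text{ or }y\in\Omega_*\}}\big(\chi_i(x)-\chi_i(y)\big)\kk(x-y)g(x)g(y)+\frac{rp}{4(p+1)}\int_{\Omega_*}ug\nabla\chi_i .
\end{align*}
The same formulas hold for $\tilde u$ with the cut-off $\chi_i\circ\Phi^{-1}$. We pull them back by $\Phi$ and compare the two sets of formulas term by term.

Write the three square brackets in the rescaled variables of the cores. They become explicit functions of these variables and of $\ba$. Since $r\le e^{-cp}$ and $\eps_jR/r\le e^{-cp}$, they are $O(e^{-cp})$ together with their first derivatives in $\ba$. The densities are bounded in $L^1$ and differ by $O(N)$ in $L^1$. So these terms differ by $O(e^{-cp}N)$.

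Each of the other terms contains a factor $g$ restricted to $\Omega_*$, which is controlled by \eqref{outerdiff}. The weights $K(|x-x_i|)$, $r(\chi_i(x)-\chi_i(y))\kk(x-y)$ and $ru\nabla\chi_i$ are $O(p)$ on the domains of integration. By \eqref{kernels} and Step 2 they differ from their counterparts by $O(pN)$. So these terms also differ by $O(e^{-cp}N)$.

We have shown that $|\mathcal R-\tilde{\mathcal R}|\le e^{-cp}N$. Now \eqref{inv}, \eqref{corediff} and \eqref{NTheta} give $\Theta\le e^{-cp}\Theta$. Hence $\Theta=N=0$ and $\Phi$ is the identity.
\end{proof}

\begin{lemma}\label{sym}
Let $u$ be of type {\rm(P$_k$)}. For large $p$, the points $x_1,\dots,x_k$ are the vertices of a regular $k$-gon with centre $x_0$, and the symmetry group of $u$ is that of this polygon. The maximum of $u$ is attained exactly at the vertices, and the minimum exactly at $x_0$.
\end{lemma}

\begin{proof}
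Normalize $u$ by \eqref{normal}. There are $2k$ orthogonal maps $O$ which send $x_1$ to a positive multiple of one of $x_1,\dots,x_k$. For each of them, $u\circ O$ satisfies \eqref{normal} with the points $O^{-1}x_j$ suitably relabelled. By Proposition \ref{unique}, $u\circ O=u$ and $O$ permutes the $x_j$. So these maps form the dihedral group, and the polygon is regular.

Away from the leaves, $v$ lies strictly between $\sigma_0$ and $\sigma_1$. By Proposition \ref{tree}(iv), the extrema of $u$ are therefore attained in the cores. By Lemma \ref{decay} and the $C^2_{loc}$ convergence to $U$, each $w_i$ has its only maximum point in $B(0,R)$ at the origin. This locates the extrema. In particular every symmetry of $u$ preserves the polygon.
\end{proof}

\subsection{Towers are radial}

We use the classification of Prajapat and Tarantello \cite{PT}. If $\beta>1$ is not an integer, $-\Delta W=e^W-4\pi(\beta-1)\delta_0$ in $\R^2$ and $\int e^W<\infty$, then
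\begin{equation}\label{PT}
e^{W(z)}=\frac{8\beta^2\mu|z|^{2\beta-2}}{(1+\mu|z|^{2\beta})^2}\qquad\mbox{for some }\mu>0 .
\end{equation}
We shall apply it with $\beta:=1+2\theta\in(5,6)$.

\begin{proposition}\label{radial}
If $u$ is of type {\rm(T)}, then for large $p$ it is radial about $x_0$ and has exactly one node.
\end{proposition}

\begin{proof}
Translate so that $x_0=0$. Any other index $j\in I$ has $t_j=t_{0j}=t_*$ and $u_j\to m$.

\emph{Step 1: blow-up at the level $t_*$.} Let $s=s_p$ have level tending to $t_*$. Let $Z\ni0$ be the set of finite limits of the points $x_j/s$, and fix $z_0\notin Z$. The functions $V_p(z):=s^2p|u(sz)|^{p-1}$ are locally bounded outside $Z$ by \eqref{weak}. The functions $\frac pm(u(sz)-u(sz_0))$ are locally bounded outside $Z$ by \eqref{oscb}, and bounded in $W^{1,1}_{loc}(\R^2)$ by \eqref{green}. Also $u(sz)\to m$ outside $Z$. Hence $V_p\to V$ locally uniformly outside $Z$, and
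\[
\frac{s^2}mg(sz)\,dz\rightharpoonup\frac V{8\pi}\,dz+\sum_{\zeta\in Z}a_\zeta\delta_\zeta,\qquad\int V<\infty .
\]
Moreover, either $V\equiv0$, or $V=e^W$ with $-\Delta W=e^W+8\pi\sum a_\zeta\delta_\zeta$. In the second case $W\ge-4a_\zeta\log|z-\zeta|-C$ near $\zeta$, so the integrability of $V$ forces $a_\zeta<1/2$ for all $\zeta\in Z$.

Let $a_\infty$ be the total mass of the limit measure. If $\eta_p\to0$ slowly enough, Lemma \ref{gap} applies to the discs $B(x_j,\eta_ps)$ with $x_j/s$ bounded, and to $B(0,s/\eta_p)$. For small $\eta>0$ we have $u=m+O(\eta)+o(1)$ in $B_0(t_*-\eta)\setminus B_0(t_*+\eta)$; this follows from \eqref{onA} and $u_j\to m$. On $B_0(t_*+\eta)$ the integrals of $g$ and $ug$ tend to $-\theta m$ and $\theta^2m^2$. Lemma \ref{gap} therefore gives
\[
a_\zeta^2=a_\zeta\quad(\zeta\ne0),\qquad a^2-a=\theta^2+\theta\quad\mbox{for }a=a_0,\ a_\infty .
\]
So $a_0,a_\infty\in\{-\theta,1+\theta\}$. For $\zeta\ne0$ we get $a_\zeta=1$, since the corresponding disc contains a spike and $g>0$ in it.

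If $Z\ne\{0\}$, it follows that $V\equiv0$ and that $a_\infty-a_0$ is a positive integer. This is impossible, because $1+2\theta$ is not an integer. The choice $s=|x_j|$ now shows that $I=\{0\}$. For general $s$ we conclude that either $V\equiv0$, or $a_0=-\theta$ and $V$ is given by \eqref{PT}.

\emph{Step 2: symmetry.} The angular derivative $\xi:=x^\perp\cdot\nabla u$ solves $-\Delta\xi+\xi=p|u|^{p-1}\xi$ and tends to $0$ at infinity. It has mean zero on every circle about the origin. Moreover $\xi(0)=0$ and $\nabla\xi(0)=0$, because $\nabla u(0)=0$.

Suppose that $\xi\not\equiv0$ along a subsequence. Normalize it so that $\max|\xi|=1$, and let the maximum be attained at distance $s$ from the origin. At that point $p|u|^{p-1}\ge1$, so $s\le e^{-cp}$ by \eqref{osca}. If $s=O(\eps_0)$, then $\xi(\eps_0\,\cdot)$ converges to a nonzero bounded function, contradicting \eqref{nondeg}.

Otherwise $s/\eps_0\to\infty$, and the level of $s$ tends to some $t\in(0,t_0]$. Then $s^2p|u(sz)|^{p-1}\to V$ locally uniformly in $\R^2\setminus\{0\}$. If $t$ is not a contact point, $V\equiv0$ by Proposition \ref{tree}(iv). If $t=t_0$, then $V\equiv0$ by Lemma \ref{decay}. If $t=t_*$, then $V$ is as in Step 1. So $\xi(s\,\cdot)$ converges to a nonzero bounded solution of $-\Delta\xi=V\xi$ in $\R^2\setminus\{0\}$, with mean zero on circles. Its $n$-th Fourier coefficient, $n\ge1$, is a combination of the two functions
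\[
|z|^{\pm n}\quad\mbox{if }V\equiv0,\qquad\qquad|z|^{\pm n}\Big(\pm n+\beta\,\frac{1-\mu|z|^{2\beta}}{1+\mu|z|^{2\beta}}\Big)\quad\mbox{otherwise}.
\]
Since $n\ne\beta$, no nontrivial combination is bounded. This contradiction shows that $u$ is radial.

\emph{Step 3: the number of nodes.} As a function of the level of $|x|$, $u$ converges uniformly to $v$, extended by a constant beyond $t_0$. The sets $\{v\ge1/2\}$ and $\{v\le-1/2\}$ are intervals. So $\{u\ge1\}$ lies in an annulus where $u>0$, and $\{u\le-1\}$ lies in a disc where $u<0$. Every nodal domain contains a point where $|u|\ge1$. Hence there are exactly two nodal domains.
\end{proof}

\subsection{Existence}

We minimize in symmetry classes, as is done in the disc in \cite{GI}.

\begin{proposition}\label{exist}
For large $p$ there are sign-changing solutions $u_{4,p}$, $u_{5,p}$ and $u_{{\rm rad},p}$ of \eqref{P} such that $u_{k,p}$ is invariant under the rotation by $2\pi/k$, $u_{{\rm rad},p}$ is radial, and
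\[
\limsup\E_p(u_{k,p})\le8\pi e\lambda_k,\qquad\limsup\E_p(u_{{\rm rad},p})\le8\pi e\lr .
\]
\end{proposition}

\begin{proof}
\emph{Test functions.} For $k=4,5$ let $\sigma_j$ be as in (P$_k$) and $t_j=\log\sigma_j^2$. From \eqref{constants} one checks that
\[
t_i>\tau_k,\qquad\sigma_it_i+\tau_k\sum_{j\ne i}\sigma_j=\sigma_i .
\]
Let $z_0=0$ and $z_j=e^{-p\tau_k/4}e^{2\pi{\rm i}j/k}$ for $j=1,\dots,k$. With $\psi_t$ as in \eqref{psi}, put $\phi:=\sum_j\sigma_j\psi_{t_j}(\cdot-z_j)$. Then $\phi=\sigma_i+o(1)$ on $B(z_i,e^{-pt_i/4})$, so that $\liminf\|\phi^\pm\|_{p+1}\ge1$. Also $p\int\phi^2\to0$. The measure $-\frac p{8\pi}\Delta\psi_t$ is the difference of the uniform probability measures on the circles of radii $e^{-pt/4}$ and $1$. Hence
\[
\frac p{8\pi}\int|\nabla\phi|^2\to\sum_i\sigma_i^2=e\lambda_k .
\]

In the radial case take $\phi(x):=v(\frac4p\log^+\frac1{|x|})$. Here $v$ is the piecewise affine function with $v(0)=0$, $v(t_*)=m$ and $v=-\theta m$ on $[t_0,\infty)$, where $t_*,m$ are as in (T) and $t_0=\log(\theta m)^2=t_*+1+1/\theta$. Again $\liminf\|\phi^\pm\|_{p+1}\ge1$ and $p\int\phi^2\to0$, while
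\[
\frac p{8\pi}\int|\nabla\phi|^2=\int(v')^2dt=(1+\theta)^2m^2=e\lr .
\]
In each of the three cases, with the corresponding constant $\lambda$,
\begin{equation}\label{test}
\mathcal S_p(\phi^+)+\mathcal S_p(\phi^-)\le8\pi e\lambda+o(1)<5E_p\qquad\mbox{for large }p .
\end{equation}

\emph{Compactness.} Fix such a $p$. In $B(0,L)$, $L\ge2$, minimization on the nodal Nehari set of invariant functions \cite{CCN,BW} gives an invariant sign-changing solution $u_L$ of the Dirichlet problem. It satisfies
\[
\E_p(u_L)=\mathcal S_p(u_L^+)+\mathcal S_p(u_L^-)\le\mathcal S_p(\phi^+)+\mathcal S_p(\phi^-).
\]
Along a sequence $L\to\infty$, $u_L$ converges weakly to an invariant solution of \eqref{P} obeying the same energy bound. It remains to show that this solution changes sign.

Suppose for instance that $u_L^+\rightharpoonup0$. Then $u_L^+\to0$ in $L^{p+1}_{loc}$, while $\|u_L^+\|_{p+1}$ is bounded below. In all three cases $u_L^+$ is invariant under a rotation of order $k\ge4$. Given an integer $n$, choose an orbit of $k$ sectors of opening $2\pi/(kn)$ which carries at most the fraction $1/n$ of $\int(u_L^+)^{p+1}$. Multiply $u_L^+$ by an invariant cut-off with gradient $O(1/n)$ that vanishes on the bisectors of these sectors and on $B(0,n^2)$, and equals $1$ outside the sectors and $B(0,2n^2)$. The product is a sum of $k$ congruent functions with disjoint supports, so its value of $\mathcal S_p$ is at least $kE_p$. Letting $L\to\infty$ and then $n\to\infty$, we get $\liminf\mathcal S_p(u_L^+)\ge4E_p$. Since $\mathcal S_p(u_L^-)\ge E_p$, this contradicts \eqref{test}.
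\end{proof}

\begin{proof}[Proof of Theorems \ref{T2} and \ref{T3}]
By Theorem \ref{T1}, every sequence of the solutions in Proposition \ref{exist} has a subsequence which, up to sign, is of type (P$_4$), (P$_5$) or (T). For $u_{4,p}$ the energy bound leaves only (P$_4$). For $u_{5,p}$ it leaves (P$_4$) and (P$_5$), and the first is incompatible with a rotational symmetry of order five by Lemma \ref{sym}. By the same lemma $u_{{\rm rad},p}$ is of type (T), so it has one node by Proposition \ref{radial}. This gives the limits of the energies. In particular, for large $p$ the four solutions have different energies, all below $(5-\delta)E_p$. The description of $u_{k,p}$ follows from (P$_k$) and Lemma \ref{sym}.

Suppose that, along a sequence $p\to+\infty$, there were a further nontrivial solution $u$ with $\E_p(u)\le(5-\delta)E_p$. We pass to a subsequence and argue up to sign and isometries. If $u$ is of type (S), then $u=Q_p$ by Proposition \ref{nofew} and Theorem \ref{T1}. If it is of type (P$_k$), then $u=u_{k,p}$ by Proposition \ref{unique}. If it is of type (T), it is radial with one node by Proposition \ref{radial}. Problem \eqref{P} has only one such solution with $u(0)>0$ (see \cite[Theorem 1.1]{CGY} and \cite[Section 6]{ZZ}), so $u=u_{{\rm rad},p}$. Each case is a contradiction, and Theorem \ref{T3} is proved. Theorem \ref{T2} follows because $\lambda_4<\lambda_5<\lr$.
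\end{proof}

\end{document}
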